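# Constant-factor approximation for vertex deletion to every minor-closed class

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every proper minor-closed class $\mathcal C$, we give a constant-factor approximation algorithm for deleting the fewest vertices of a graph so that the result lies in $\mathcal C$. It runs in expected polynomial time. Such algorithms were known only when $\mathcal C$ excludes a planar graph, and the question was open even for Vertex Planarization. We also give an $O(\log \mathrm{OPT})$-approximation for hitting any finite family of topological minors, with a tight fractional Erdős–Pósa bound.

## 1. Introduction

Let $\mathcal C$ be a proper minor-closed class. In **$\mathcal C$-Deletion** we are given an $n$-vertex graph $G$ and seek a smallest set $S$ with $G-S\in\mathcal C$. Its size is denoted by $\mathrm{OPT}$. When $\mathcal C$ is the class of planar graphs, this is **Vertex Planarization**.

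### Previous results

If $\mathcal C$ excludes a planar graph, a constant-factor approximation was given by Fomin, Lokshtanov, Misra and Saurabh [8]. See [12] for a deterministic algorithm and [26] for vertex weights.

For Vertex Planarization the best known ratios were the following.

- Kawarabayashi and Sidiropoulos [14] obtained $O(n^\varepsilon)$ in polynomial time, and $(\log n)^{O(1)}$ in quasi-polynomial time.
- For maximum degree $\Delta$, they obtained $\Delta^{O(1)}\log^{3.5}n$ in polynomial time [15].
- Jansen and Włodarczyk [13] improved the first two ratios to $O(\mathrm{OPT}^\varepsilon)$ and $O(\log^{32}\mathrm{OPT})$.

Jansen and Włodarczyk call a constant-factor approximation a major open problem. Following [8], they note that none was known for any $\mathcal C$ containing all planar graphs.

For a finite family $\mathcal F$ of non-null graphs, let $\tau(G)$ be the least number of vertices meeting every subdivision in $G$ of a member of $\mathcal F$. Let $\tau^*(G)$ be its linear relaxation, which equals the fractional packing number of these subdivisions. Liu's half-integral Erdős–Pósa theorem [16] bounds $\tau$ by some function of $\tau^*$; see [19] for a constructive treatment of minors. A bound of order $k\log k$ was known for minor models of a planar graph, even with integral packings [3].

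### New results

**Theorem 1.** For every proper minor-closed class $\mathcal C$ there are a constant $C$ and a randomized algorithm with the following property. Given $G$, it runs in expected polynomial time and always returns a set $S$ with $G-S\in\mathcal C$ and $|S|\le C\cdot\mathrm{OPT}$.

This covers deletion to planar graphs, to graphs embeddable in a fixed surface, and to $K_r$-minor-free graphs.

**Theorem 2.** Fix a finite family $\mathcal F$.

1. Every graph satisfies $\tau=O(\tau^*\log(2+\tau^*))$. A hitting set of size $O(\tau\log(2+\tau))$ can be found in deterministic polynomial time.
2. For fixed $r$, every $K_r$-minor-free graph satisfies $\tau=O(\tau^*)$.

The first bound is tight whenever all members of $\mathcal F$ contain a cycle. Indeed, regular graphs of large constant degree and girth $\Omega(\log n)$ have $\tau^*=O(n/\log n)$, while $\tau=\Omega(n)$ by Mader's density theorem [17].

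Both theorems come from a decomposition theorem for linkages. An *$h$-linkage* is a union of at most $h$ disjoint paths, where one-vertex paths are allowed. Two linkages are *equivalent* if their paths have the same pairs of ends.

**Theorem 3.** Fix $h$ and $\varepsilon>0$. Let $G$ have positive vertex lengths with sum $X$. There is a set $Y$ of $O(X\log(2+X))$ vertices such that every $h$-linkage in $G-Y$ is equivalent to a linkage in $G$ of length at most $\varepsilon$. If $G$ excludes a fixed minor, then $O(X)$ vertices suffice.

The constants are very large, and the exponent of the running time depends on $\mathcal C$ or $\mathcal F$. All deletion costs are one. We make no claim about weighted deletion.

### Method

Our reduction to a tangle is in the spirit of Robertson and Seymour's paper on disjoint Kuratowski graphs [24]. They delete small separators with an obstruction on each side until a single tangle remains. They then use the connectivity around that tangle to build obstructions that occupy little room.

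We take loosely analogous steps, with the lengths of a fractional solution in place of the packing number. Section 5 produces pieces in which any two sets of substantial length are joined by many short disjoint paths. Sections 3 and 4 use the resulting tangle to make any surviving obstruction short, which violates the linear program. Section 6 removes the logarithmic loss for minor-closed classes.

## 2. Conventions and cited tools

Graphs are finite and simple. A *length function* $x$ gives each vertex a positive length, rational when it is the input of an algorithm. For a vertex set or subgraph $F$, we write $x(F)$ for the sum over its vertices. We use the same notation for other vertex weights. Constants introduced inside a proof are local to it.

We use the following published results.

**(T1) Irrelevant vertices** ([23]; see [11, Theorem 5.11]). For every $h$ there is $\omega=\omega(h)\ge1$ such that, in a graph of treewidth greater than $\omega$, every $h$-linkage is equivalent to one that misses some vertex.

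**(T2) Disjoint connected subgraphs** [21]. Given vertex sets of bounded total size, one can find disjoint connected subgraphs containing the respective sets, or decide that none exist, in polynomial time. In particular, one can find linkages with prescribed ends, and subdivisions of a fixed graph.

**(T3) Grids in tangles** ([20]; see [18, 1.1]). For every $g$ there is $\theta$ with the following property. For every tangle $\mathcal T$ of order at least $\theta$, there is a minor model of the $g\times g$ grid such that no $(A,B)\in\mathcal T$ of order less than $g$ has all branch sets of a row inside $A$.

**(T4) Confluent flows** [5]. Suppose that nonnegative vertex demands can be routed fractionally to a set of sinks so that each vertex carries at most $\kappa$ units, counting flow that starts or ends there. Then one can find in polynomial time disjoint connected sets, each containing a sink, and reduced demands supported on these sets, such that:

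- each set has reduced demand at most $\kappa$;
- at least one third of the total demand is retained.

**(T5) Strong padded decompositions** [1, 7]. For every $r$ there is $\beta$ with the following property. Given a $K_r$-minor-free graph with positive edge lengths, and $\Delta>0$, one can sample in polynomial time a partition of its vertices into sets inducing subgraphs of diameter at most $\Delta$. Each closed ball of radius $\ell$ is split with probability at most $\beta\ell/\Delta$.

We also use that graphs in a proper minor-closed class have linearly many edges [17].

Two definitions are used throughout.

- A set $Y$ is **$\delta$-separating** for $(G,x)$ if any two vertices, possibly equal, in the same component of $G-Y$ are joined by a path of $G$ of length at most $\delta$.
- A set $Y$ is **$(k,\eta)$-linking** for $(G,x)$ if every vertex outside $Y$ has length at most $\eta$, and the following holds. Whenever $A,B$ are vertex sets in the same component of $G-Y$ with $x(A),x(B)\ge\eta$, there are $k$ disjoint paths of $G$ from $A$ to $B$, of total length at most $\eta$.

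In both definitions the paths may use vertices of $Y$.

## 3. A weighted irrelevant vertex theorem

**Lemma 4.** Suppose $U$ contains a minor model of a graph of treewidth greater than $\omega(h)$. Then every $h$-linkage in $U$ is equivalent to one that misses an entire branch set.

*Proof.* Use induction on $|V(U)|$. By (T1), some equivalent linkage misses a vertex $v$. If $\{v\}$ is a branch set, we are done. If $v$ lies in no branch set, delete it. Otherwise contract $v$ into a neighbour in its own branch set.

Both the linkage and the model survive, so induction applies. The resulting linkage lifts to an equivalent linkage in $U$ that misses the corresponding branch set. ∎

**Theorem 5.** For every $h$ there are $\theta$ and $c\in(0,1)$ with the following property. Let $w$ be nonnegative vertex weights on a graph $U$, with $w(U)=1$. Suppose that $U-Z$ has a component of weight greater than $2/3$ whenever $|Z|<\theta$. Then every $h$-linkage in $U$ is equivalent to one of weight at most $1-c$, which can be found in polynomial time.

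*Proof.* Put
$$\omega=\omega(h),\qquad d=\omega+2,\qquad t=d\,(2(h+d))^d,\qquad s=37t,\qquad c=1/s.$$
Take $\theta\ge s$ satisfying (T3) for $g=(\omega+1)s$. Call the component in the hypothesis the *heavy* component of $U-Z$. In this proof, "linkage" always means one equivalent to the given linkage. We seek one that misses weight at least $1/s$.

**Step 1: an avoidable connected set.** Consider the separations $(A,B)$ of order less than $\theta$ for which $B$ contains the heavy component of $U-V(A\cap B)$. They all have $w(A)<1/3$, so they form a tangle.

Take the grid model given by (T3) and divide it into $s\times s$ blocks. The blocks form a model of the $(\omega+1)\times(\omega+1)$ grid, which has treewidth $\omega+1$. By Lemma 4, some linkage misses the vertex set $C$ of a block.

Choose $R\subseteq C$ with one vertex from each of the $s$ rows through this block. If $|Z|<s$, one of these rows avoids $Z$. That row is connected, so by (T3) it lies in the heavy component of $U-Z$. Hence
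$$R\text{ meets the heavy component of }U-Z\text{ whenever }|Z|<s.\tag{1}$$

From now on we use only that $C$ is connected, is missed by a linkage, and contains an $s$-set satisfying (1). Such a $C$ can be found in polynomial time: try all $s$-sets $R$, test (1) by enumeration, and apply (T2). We may assume $w(C)<1/6$, since otherwise we are done.

**Step 2: connecting the weight to $C$.** In $U-C$, give each vertex $v$ supply $w(v)$ and capacity $1/s$. Let the neighbours of $C$ be the sinks.

We claim that a flow of value at least $1/2$ exists. A cut consists of a set $Z\subseteq V(U)\setminus C$ together with the supplies of all vertices that can still reach a sink. If $|Z|\ge s$, its capacity is at least $1$. Otherwise (1) shows that the heavy component of $U-Z$ contains $C$. All its other vertices can then reach a sink, so the capacity exceeds $2/3-1/6$. This proves the claim.

By (T4), there are disjoint connected sets $B_1,B_2,\dots$ in $U-C$, each containing a neighbour of $C$, and weights $w'\le w$ supported on them, such that
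$$w'(B_i)\le 1/s,\qquad \sum_i w'(B_i)\ge 1/6.$$

**Step 3: reducing the treewidth.** Start with $U-C$. While some linkage in the current graph misses a vertex $v$, do the following. If $v$ belongs to a set $B_i$ that currently has at least two vertices, contract $v$ into a neighbour in $B_i$ and add their $w'$-weights. Otherwise delete $v$.

A linkage survives each operation. Let $J$ be the final graph and $L$ a linkage in it. Every linkage in $J$ is spanning, so $\operatorname{tw}(J)\le\omega$ by (T1).

Form $J^+$ by adding a vertex $z$ that represents the contracted set $C$. Each surviving $B_i$ is connected and contains a neighbour of $z$. A linkage in $J^+$ lifts to one in $U$ that uses only the sets represented by its vertices.

If $w'(J)\le1/12$, the lift of $L$ misses weight at least $1/12$, and we are done. So assume $w'(J)>1/12$.

Choose vertices $a_1,\dots,a_t$ in distinct sets $B_i$ such that every subpath of $L$ containing two of them has $w'$-weight at least $1/s$. This can be done greedily among the vertices of positive weight. Each choice excludes weight at most $1/s$ in its set $B_i$ and at most $2/s$ along $L$, and $3t/s<1/12$.

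Let $W_i$ be a path from $a_i$ to $z$ through the set containing $a_i$. These paths are disjoint except at $z$. It now suffices to find a linkage in $J^+$ that misses a subpath of $L$ containing two of the $a_i$.

**Step 4: repeated rerouting.** Put $L_0=L$, $C_0=\{z\}$ and $I_0=\{1,\dots,t\}$. For $j=1,\dots,d$ we construct a linkage $L_j$ in $J^+$, a subpath $C_j$ of $L$, and a set $I_j\subseteq I_{j-1}$. Write $D_j=L-(C_1\cup\dots\cup C_j)$. We maintain the following.

- **(a)** The paths $C_1,\dots,C_j$ are disjoint, and $D_j$ has at most $h+j$ components.
- **(b)** The linkage $L_j$ contains $D_j$ and misses $C_j$.
- **(c)** For $i\in I_j$, the path $W_i$ meets each of $C_0,\dots,C_j$, and $a_i\notin C_0\cup\dots\cup C_{j-1}$.
- **(d)** For $i\in I_j$, the initial segment $W_i^j$ of $W_i$, ending at its first vertex in $C_j$, meets $L_j$ only in $D_j$.
- **(e)** $|I_j|\ge d\,(2(h+d))^{d-j}$.

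These hold for $j=0$. Suppose they hold for some $j<d$. If $C_j$ contains two of the $a_i$, we stop, since $L_j$ is the required linkage.

Otherwise $a_i\in D_j$ for all but at most one $i\in I_j$. For each such $i$, let $b_i$ be the last vertex of $W_i^j$ in $D_j$. Let $R_i$ be the part of $W_i^j$ from $b_i$ to $C_j$. By (d), $R_i$ meets $L_j$ only in $b_i$.

Some component of $D_j$ contains at least $(|I_j|-1)/(h+j)$ of the vertices $b_i$. Let $b_p,b_q$ be the two extreme ones on this path. Let $C_{j+1}$ be the subpath strictly between them, and put $I_{j+1}=\{i:b_i\in C_{j+1}\}$. Then
$$|I_{j+1}|\ge \frac{|I_j|-1}{h+j}-2\ge\frac{|I_j|}{2(h+d)}.$$

Obtain $L_{j+1}$ from $L_j$ by replacing the subpath from $b_p$ to $b_q$ with a path in $R_p\cup C_j\cup R_q$. The new path meets $L_j$ only in its ends, so $L_{j+1}$ is a linkage.

Conditions (a), (b), (c) and (e) follow directly. For (d), the segment $W_i^{j+1}$ ends at or before $b_i$. It therefore avoids $C_j$, $R_p$ and $R_q$, and so meets $L_{j+1}$ only in $D_{j+1}$.

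Suppose the construction reaches $j=d$. Then $J$ contains $d$ disjoint paths $C_1,\dots,C_d$ and $d$ disjoint paths $W_i-z$, and each path of the first family meets each path of the second. The unions of one path from each family are connected and pairwise intersect. No set of fewer than $d$ vertices meets them all.

By the Helly property of subtrees, every tree-decomposition of $J$ has a bag meeting all these unions. Thus $\operatorname{tw}(J)\ge d-1>\omega$, a contradiction. So the construction stops earlier with the required linkage. ∎

## 4. Linking sets make linkages short

We now apply Theorem 5 repeatedly. Each rerouting introduces new paths, and these may themselves need shortening later. We handle this by choosing all the new paths canonically in advance.

**Lemma 6.** For every $h$ there are $\theta$ and $M$ with the following property. If $Y$ is $(\theta,\eta)$-linking for $(G,x)$, then every $h$-linkage $L_0$ in $G-Y$ is equivalent to a linkage in $G$ of length at most $M\eta$. It can be found in polynomial time.

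*Proof.* Take $\theta,c$ from Theorem 5, and put
$$K=3\theta+2^{\theta^3},\qquad M_0=5\theta\bigl(10(\theta+h)K+\theta\bigr),\qquad M=4hM_0/c.$$

Cut each path $P$ of $L_0$ into disjoint subpaths, called *intervals*, with lengths in $[\eta,2\eta)$, and a remainder of length less than $\eta$. Call $P$ *long* if it has at least $\theta$ intervals. In that case designate $\theta$ of its intervals as its *roots*.

Number the vertices of $G$ as $v_1,\dots,v_n$. Let $I$ be an interval of a long path, and let $R\ne I$ be a root of that path. Among all unions $W$ of $\theta$ disjoint paths of $G$ from $I$ to $R$, choose $W(I,R)$ to minimize lexicographically the cost
$$\Bigl(x(W),\ \sum_{v_i\in W}2^i\Bigr).$$
This is a minimum-cost flow computation. The cost is additive over vertices, and the optimal vertex set is unique. Since $Y$ is linking, $x(W(I,R))\le\eta$.

The *unit* $N(I)$ is the vertex set of the union of $I$, all roots of its path, and all the systems $W(I,R)$. Thus $x(N(I))\le5\theta\eta$.

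For a long path $P$, let $V_P$ be the union of the units of its intervals. Let $\widehat G$ be the subgraph induced by $V(L_0)$ and all the sets $V_P$. Every vertex of $\widehat G$ has length at most $\eta$. The vertices of $\widehat G$ in no $V_P$ have total length at most $2h\theta\eta$.

Fix a long path $P$. Let $U$ be an induced subgraph containing the units of all its roots, and let $Z\subseteq V(U)$ with $|Z|<\theta$. Some root avoids $Z$. Any two roots avoiding $Z$ are joined in $U-Z$, because $U$ contains $\theta$ disjoint paths between them. Call the component containing these roots the *main* component of $U-Z$.

**Claim.** Suppose $U$ also contains units $N(I_1),\dots,N(I_K)$ of intervals of $P$, and
$$a_j\in N(I_j)\setminus\bigcup_{i<j}N(I_i)\qquad(1\le j\le K).\tag{2}$$
Then some $a_j$ lies in the main component.

*Proof of the claim.* Suppose not. Let $\Pi$ be the set of vertices of $U-Z$ outside the main component. By (2), the vertices $a_j$ are distinct, and so are the intervals $I_j$.

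Discard each index $j$ for which $a_j\in Z$, or $I_j$ meets $Z$, or $I_j$ is a root. More than $2^{\theta^3}$ indices remain. For each of them $a_j\in\Pi$. Also $I_j$ lies in the main component, since it has $\theta$ disjoint paths to a root avoiding $Z$.

Orient the paths of $W(I_j,R)$ towards $R$. Each maximal subpath inside $\Pi$ is preceded by a vertex $z\in Z$. It is either followed by a vertex $z'\in Z$, or it ends the path in $R$. Record $(z,z')$ in the first case and $(z,*)$ in the second.

Over all $\theta$ roots there are at most $2^{\theta^3}$ possible records. So two remaining indices $i<j$ have the same record for every root.

For a root $R$, exchange the corresponding subpaths inside $\Pi$ between $W(I_i,R)$ and $W(I_j,R)$. This gives two valid systems of disjoint paths, from $I_i$ and from $I_j$ to $R$. Their total cost is unchanged, so both are optimal.

By uniqueness, $W(I_i,R)$ and $W(I_j,R)$ have the same vertices in $\Pi$. This holds for every $R$, so $N(I_i)\cap\Pi=N(I_j)\cap\Pi$. That contradicts (2), and proves the claim.

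Now let $L$ be a linkage in $\widehat G$, equivalent to $L_0$, of length $m>M\eta$. Since $M\ge4h\theta$, some long path $P$ satisfies
$$\mu:=x(V(L)\cap V_P)\ge \frac m{2h}.$$
Let $w$ equal $x$ on $V(L)\cap V_P$ and zero elsewhere. Put $\lambda=\mu/(10(\theta+h))$. The choice of $M$ gives $\lambda>5\theta K\eta$.

Cut $L$ into at most $10(\theta+h)$ disjoint subpaths, called *pieces*, with $w$-weights in $[\lambda,2\lambda)$, and at most $h$ remainders of weight less than $\lambda$. No $K$ units cover all the weight of a piece. So in each piece we can greedily choose vertices $a_1,\dots,a_K$, with units of intervals of $P$, satisfying (2).

Let $U$ be induced by $V(L)$, all the chosen units, and the units of the roots of $P$. Then $U\subseteq\widehat G$ and
$$x(V(U)\setminus V(L))\le M_0\eta.$$

Let $|Z|<\theta$. By the claim, every piece avoiding $Z$ lies in the main component of $U-Z$. That component therefore has weight at least
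$$\mu-(2\theta+h)\lambda\ge4\mu/5.$$

Theorem 5 applies to $U$ with weights $w/\mu$. It gives an equivalent linkage $L'\subseteq U$ with
$$x(L')\le m-c\mu+M_0\eta\le\Bigl(1-\frac c{4h}\Bigr)m.$$
Initially $x(L_0)\le n\eta$. So after $O(\log n)$ repetitions the length is at most $M\eta$. ∎

## 5. From separating sets to linking sets

We raise the number of short disjoint paths one at a time. The first lemma uses distances in a residual network, as in the successive shortest path method [25].

**Lemma 7.** Let $P_1,\dots,P_k$ be disjoint paths in $(G,x)$ from a set $T$ to a set $R$, and let $\gamma>0$. One can compute $y\ge0$ with $y(G)\le k\gamma$ such that the following holds.

If a vertex $u$ is joined to $T$ by a path of $(x+y)$-length less than $\gamma$, then there is a set $N_u$ with $x(N_u)<\gamma$ and this property. Let $U$ be an induced subgraph containing $T$, $u$, $N_u$ and all the $P_i$. If $|Z|\le k$, $u\notin Z$, and $U-Z$ has no path from $T$ to $R$, then $U-Z$ has a path from $T$ to $u$.

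*Proof.* Define a digraph on $V(G)$ with two kinds of arcs.

- If $v$ lies on no $P_i$, there is an arc of cost $x(v)$ from $v$ to each of its neighbours.
- If $v\in P_i$, there is an arc of cost zero from $v$ to each vertex equal or adjacent to a vertex strictly before $v$ on $P_i$.

Let $\pi(v)$ be the minimum of $\gamma$ and the distance from $T$ to $v$ in this digraph. Then $\pi$ is nondecreasing along each $P_i$.

For $v\in P_i$ with successor $v^+$, put $y(v)=\pi(v^+)-\pi(v)$. For the last vertex $v$ of $P_i$, put $y(v)=\gamma-\pi(v)$. Put $y=0$ elsewhere. By telescoping, $y(G)\le k\gamma$.

Every edge $vv'$ of $G$ satisfies $\pi(v')\le\pi(v)+x(v)+y(v)$. Hence $\pi(u)<\gamma$ for every $u$ as in the statement. Take a cheapest directed path from $T$ to $u$. Let $N_u$ consist of its vertices, other than $u$, that lie on no $P_i$. Then $x(N_u)<\gamma$.

Let $U$ and $Z$ be as in the statement. Let $\Omega$ be the set of vertices reachable from $T\setminus Z$ in $U-Z$. The set $Z$ consists of exactly one vertex $z_i$ from each $P_i$. The vertices of $P_i$ before $z_i$ lie in $\Omega$, and those after $z_i$ do not.

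Our directed path lies in $V(U)$ and starts in $\Omega\cup Z$. Consider one of its arcs, with tail $v\in\Omega\cup Z$. If $v$ is on no $P_i$, then $v\in\Omega$. If $v\in P_i$, then all vertices before $v$ on $P_i$ are in $\Omega$. In both cases the head lies in $\Omega\cup Z$. Thus $u\in\Omega\cup Z$, and since $u\notin Z$, we have $u\in\Omega$. ∎

**Lemma 8.** For all $k\ge1$ and $\eta>0$ there are positive constants $q,b,\delta$ and a polynomial-time procedure with the following behaviour on input $(G,x)$.

It makes at most $q$ requests, each for a $\delta$-separating set of a pair $(G',x')$. Here $G'$ is an induced subgraph of $G$, $x'\ge x$ on $G'$, and $x'(G')\le b\,x(G)$. It returns a $(k,\eta)$-linking set consisting of the answers and at most $b\,x(G)$ further vertices.

*Proof.* A separating set remains separating when its parameter increases. So we may use finitely many parameters and let $\delta$ be the smallest.

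We use induction on $k$. For $k=1$, an $\eta$-separating set suffices. To pass from $k$ to $k+1$, put
$$\gamma=\frac{\eta}{16(k+1)^3}.$$
By induction, obtain a $(k,\gamma)$-linking set $Y_1$.

**Groups.** In each component $Q$ of $G-Y_1$ we find disjoint sets, called *groups*, with lengths in $[\gamma,2\gamma]$. They cover all of $Q$ except a set of length less than $\gamma$. Each group $T$ has a *hub* $s\in Q$ such that $T\cup\{s\}$ is connected.

To find them, root a spanning tree of $Q$. Choose a lowest vertex $s$ whose subtree has length at least $\gamma$. If its child subtrees have total length at least $\gamma$, take a minimal union of them with length at least $\gamma$. Otherwise take the whole subtree. Remove this group, with hub $s$, and repeat.

There are at most $x(G)/\gamma$ groups in all. Let $\Sigma$ be the set of their hubs.

**Construction.** In each component with at least $k+1$ groups, designate $k+1$ groups as *roots*. For every group $T$ and root $R$ in the same component, find $k$ disjoint paths from $T$ to $R$ of total length at most $\gamma$. They exist because $Y_1$ is linking, and minimum-cost flow finds them.

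Apply Lemma 7 to these paths to obtain $y_{T,R}$. Put
$$x'=x+\sum_{T,R}y_{T,R},\qquad\text{so that}\qquad x'(G)\le(1+k(k+1))\,x(G).$$

Request a $(\gamma/2)$-separating set $Y_2$ for $(G,x')$. By induction, obtain a $(k,\gamma)$-linking set $Y_3$ for $(G-\Sigma,x)$. Return
$$Y=Y_1\cup Y_2\cup Y_3\cup\Sigma.$$
The required bounds on the requests and the further vertices follow by induction.

**Verification.** Vertices outside $Y_1$ have length at most $\gamma\le\eta$. Let $A,B$ lie in one component of $G-Y$, with $x(A),x(B)\ge\eta$. They lie in one component $Q$ of $G-Y_1$. Since $\eta>(2k+1)\gamma$, each of them meets at least $k+1$ groups of $Q$.

Select $k+1$ groups meeting $A$, and a vertex of $A$ in each. Do the same for $B$. All selected vertices lie in one component of $G-Y_2$. So Lemma 7 supplies a set $N_u$ for every selected group $T$, root $R$ of $Q$, and selected vertex $u$.

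Let $U$ be the subgraph induced by the following:

- the selected groups, the roots of $Q$, and their hubs;
- the $k$ paths for each pair of a selected group and a root;
- all the sets $N_u$ just described;
- $k$ disjoint paths from $A$ to $B$ in $G-\Sigma$, of total length at most $\gamma$, which exist by the choice of $Y_3$.

Then
$$x(U)\le\bigl(9(k+1)+2(k+1)^2+4(k+1)^3+1\bigr)\gamma\le\eta.$$

Suppose a set $Z$ of at most $k$ vertices meets all paths from $A$ to $B$ in $U$. It meets each of the $k$ paths in the last item, so it contains no hub.

There are a root $R$, a group $T_A$ selected for $A$, and a group $T_B$ selected for $B$, all disjoint from $Z$. Together with its hub, each lies in one component of $U-Z$. The components of $T_A$ and $T_B$ are different. By symmetry, we may assume that $R$ is not in the component of $T_A$.

Lemma 7 now gives a path in $U-Z$ from $T_A$ to the selected vertex of $T_B$, a contradiction. By Menger's theorem, $U$ contains $k+1$ disjoint paths from $A$ to $B$. ∎

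## 6. Finding separating sets

Call a vertex set *$\rho$-tight* if any two of its vertices, possibly equal, are joined by a path of length at most $\rho$ inside the set. The next lemma is standard. Part (a) is region growing [10].

**Lemma 9.** Let $X=x(G)$.

**(a)** For fixed $\delta>0$, one can find a $\delta$-separating set of size $O(X\log(2+X))$ in polynomial time.

**(b)** Suppose $G$ is $K_r$-minor-free, where $r\ge4$, and all vertex lengths are at most $\rho/2$. In expected polynomial time one can find a partition of $V(G)$ into $\rho$-tight parts, and a set $Y_0$ of at most $2\beta X/\rho$ vertices that meets every edge between different parts.

*Proof.* (a) Pick a vertex $v$ in the remaining graph. For $u$ in its component, let $D(u)$ be the least length of a path from $v$ to $u$. If $D\le\delta/2$ throughout the component, set the component aside.

Otherwise, for $0<s\le\delta/2$, put
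$$Z_s=\{u:D(u)-x(u)<s\le D(u)\},\qquad f(s)=\int_0^s|Z_t|\,dt.$$
Each $Z_s$ is nonempty, so $s\le f(s)\le X$. Integrating $f'/f$ over $[\delta/4,\delta/2]$ shows that some $s$ in this interval satisfies
$$|Z_s|\le (4/\delta)\ln(4X/\delta)\,f(s).$$

Delete $Z_s$, set aside $\{u:D(u)<s\}$, and repeat. The part set aside has no neighbours in the remaining graph, and its vertices are pairwise joined by paths of length at most $\delta$. The value $f(s)$ is at most the total length deleted or set aside in this step. Summing over the steps proves (a).

(b) Subdivide each edge $uv$ once, and give the two halves lengths $x(u)/2$ and $x(v)/2$. The graph remains $K_r$-minor-free. Apply (T5) with $\Delta=\rho/2$ and restrict the partition to $V(G)$. The parts are $\rho$-tight.

Let $Y_0$ consist of the original vertices $v$ whose ball of radius $x(v)/2$ is split. It meets every edge between different parts, and its expected size is at most $\beta X/\rho$. Resample until its size is at most twice this bound. ∎

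In a $K_r$-minor-free graph, we can first delete the at most $2X/\delta$ vertices longer than $\delta/2$, and then apply (b) with $\rho=\delta$. This gives a $\delta$-separating set of size $O(X)$.

For Theorem 1 the input graph is arbitrary, so we use a known solution to help decompose it. A **solution** is a set $O$ with $G-O\in\mathcal C$. A **violated inequality** for $(G,x)$ is a vector $a\ge0$ such that
$$a(O)\ge1\ \text{ for every solution }O,\qquad \sum_v a(v)x(v)\le\tfrac12.$$

The next proof uses repeated contraction, as in [6], and a neighbourhood-counting argument familiar from kernelization [9].

**Lemma 10.** Fix a proper minor-closed class $\mathcal C$ and $\delta,\varepsilon>0$. There is a constant $C_1$ with the following property. Given $(G,x)$ and a solution $S$, one can find in expected polynomial time either a violated inequality or a $\delta$-separating set of size at most $\varepsilon|S|+C_1x(G)$.

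*Proof.* Choose $r\ge4$ with $K_r\notin\mathcal C$. Choose an integer $d\ge1$ such that every $H\in\mathcal C$ has at most $d|V(H)|/4$ edges.

**Short minors.** A *short minor* is a graph $\Gamma$ with a minor model in $G$, a centre in each branch set, and a path $P_e$ for each edge $e$. The path $P_e$ joins the two centres, consists of a path in one branch set followed by a path in the other, and has length at most $1/4$.

Suppose a short minor $\Gamma$ has minimum degree greater than $d$. For any solution $O$, the edges $e$ with $P_e\cap O=\emptyset$ form a minor of $G-O$. So there are at most $d|V(\Gamma)|/4\le|E(\Gamma)|/2$ of them. It follows that
$$a(v)=\frac{2\,|\{e:v\in P_e\}|}{|E(\Gamma)|}$$
is a violated inequality.

We test each short minor constructed below for a subgraph of minimum degree greater than $d$, and stop if we find one. We may therefore assume that all of them are $d$-degenerate.

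**Initialization.** Put
$$D=2d(d+1)^2,\qquad K=2dD^2,\qquad \alpha=\frac{2^{-DK-2}}{(d+1)^2}.$$
Choose $N\ge1$ with $(1-\alpha)^N\le\varepsilon$, and put $\rho_0=5^{-N}\min(\delta,1/12)$.

Remove from $G$, and from $S$, the set $Y_\infty$ of vertices longer than $\rho_0/2$. Apply Lemma 9(b) to $G-S$ with $\rho=\rho_0$, obtaining a partition and a set $Y_0$. We have $|Y_\infty|+|Y_0|=O(x(G))$.

We maintain a partition of $V(G)\setminus S$ into $\rho$-tight parts such that $Y_0$ meets every edge between different parts. Each of $N$ rounds moves at least $\alpha|S|$ vertices out of $S$ and multiplies $\rho$ by five. The set $S$ need not remain a solution. Throughout, $\rho\le1/12$ and all vertex lengths are at most $\rho$.

**One round.** Assume $S\neq\emptyset$. The graph $G[S]$ is a short minor, so we can find an independent set $I\subseteq S$ with $|I|\ge|S|/(d+1)$.

Build a graph $\Gamma$ on $I$ by processing the parts one at a time. If a part has two neighbours in $I$ that are not yet adjacent in $\Gamma$, join one such pair and call the part *used*.

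Adding each used part to the branch set of one end of its edge shows that $\Gamma$ is a short minor, with paths of length at most $3\rho$. Hence there are at most $d|I|$ used parts. We can also find a set $I'$, independent in $\Gamma$, with $|I'|\ge|I|/(d+1)$.

The neighbours in $I$ of an unused part form a clique in $\Gamma$. Therefore
$$\text{every unused part has at most one neighbour in }I'.\tag{3}$$

The bipartite adjacency graph between $I$ and the used parts is also a short minor. So it has at most $d(d+1)|I|$ edges. Let $I''$ be the set of vertices of $I'$ adjacent to at most $D$ used parts. By averaging,
$$|I''|\ge\frac{|I'|}2\ge\frac{|S|}{2(d+1)^2}.$$

Let $\Gamma^*$ be the graph on the used parts in which two parts are adjacent if they have a common neighbour in $I''$. Number the used parts adjacent to each $s\in I''$. For fixed $i<j$, the edges joining the $i$th and $j$th parts of the vertices $s$ form a short minor: add $s$ to the branch set of its $i$th part.

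Thus $\Gamma^*$ is a union of at most $D^2$ graphs that are $d$-degenerate, and so it is $K$-degenerate. Order the used parts so that each has at most $K$ earlier neighbours in $\Gamma^*$.

Suppose $s\in I''$ is adjacent to a used part, and let $m(s)$ be the earliest such part. Let $B(s)$ be the set of parts that precede $m(s)$ and are adjacent in $\Gamma^*$ to a used part adjacent to $s$. Then $|B(s)|\le DK$.

Mark each used part independently with probability $1/2$. *Keep* $s$ if $m(s)$ is marked and no member of $B(s)$ is marked. Also keep every $s\in I''$ adjacent to no used part. Each vertex of $I''$ is kept with probability at least $2^{-DK-1}$. By conditional expectations, we find a marking that keeps at least $\alpha|S|$ vertices.

If two kept vertices $s,s'$ are adjacent to the same used part $P$, then $m(s)=m(s')$. Indeed, if $m(s)<m(s')\le P$, then $m(s)$ would be a marked member of $B(s')$.

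Move each kept vertex out of $S$ and merge it with all its adjacent parts. By (3) and the preceding paragraph, a merged part either contains just one kept vertex, or all its kept vertices are adjacent to one common old part. Any two of its vertices can therefore be joined through at most three old parts and two kept vertices. So it is $5\rho$-tight.

The kept vertices are independent in $G$. Hence every edge between different new parts also joined different old parts, and meets $Y_0$. This completes the round.

After $N$ rounds, return $Y_\infty\cup Y_0\cup S$. Every remaining component lies in a $\delta$-tight part, and $S$ has shrunk to at most an $\varepsilon$ fraction of its original size. ∎

## 7. Proofs of the main theorems

### Proof of Theorem 3

Take $\theta,M$ from Lemma 6. Apply Lemma 8 with $k=\theta$ and $\eta=\varepsilon/M$. Answer its requests using Lemma 9(a), or using the remark after Lemma 9 if $G$ excludes a fixed minor. The resulting linking set has the stated size, and Lemma 6 gives the conclusion. ∎

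### From obstructions to linkages

Let $\mathcal C$ now be the class of graphs containing no subdivision of a member of a finite family $\mathcal F$. Solutions and violated inequalities are defined as before.

Every proper minor-closed class has this form. It has finitely many excluded minors [22], and containing a fixed minor is equivalent to containing a subdivision of one of finitely many graphs.

Put $h=\max_{H\in\mathcal F}(|V(H)|+|E(H)|)$. Take $\theta,M$ from Lemma 6, and put $\eta=1/(2M)$.

**Lemma 11.** Given a $(\theta,\eta)$-linking set $Y$, one can in polynomial time either verify that $Y$ is a solution, or find a subdivision of a member of $\mathcal F$ of length at most $1/2$. The indicator of its vertex set is then a violated inequality.

*Proof.* If $Y$ is not a solution, use (T2) to find a subdivision of some $H\in\mathcal F$ in $G-Y$. Its branch vertices, as one-vertex paths, and the nonempty interiors of its subdivided edges form an $h$-linkage.

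Lemma 6 gives an equivalent linkage of length at most $1/2$. Restoring the original edges at the branch vertices gives a subdivision of $H$ on the vertices of this linkage. ∎

### Approximation from rounding

The following lemma is the round-or-cut method [4], implemented with multiplicative weights [2].

**Lemma 12.** Let $f$ be nondecreasing. Suppose a procedure, given $(G,x)$, returns either a violated inequality or a solution of size at most $f(x(G))$. Then polynomially many calls find a solution of size at most $f(\mathrm{OPT})$.

*Proof.* Return the empty set if $G\in\mathcal C$. Otherwise try $k=1,2,\dots,n$ in order.

For each $k$, start with $p(v)=1$ for all $v$. Repeat the following $T=\lceil6k\ln n\rceil+1$ times. Call the procedure with $x=kp/p(G)$. If it returns a solution, stop. If it returns a violated inequality $a$, replace each $p(v)$ by $p(v)(1+a(v))$.

Each update multiplies $p(G)$ by at most $1+1/(2k)$. For an optimal solution $O$, it multiplies $\prod_{v\in O}p(v)$ by at least $1+a(O)\ge2$. If all $T$ updates occurred for $k=\mathrm{OPT}$, we would have
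$$2^{T/k}\le n\,e^{T/(2k)},$$
contrary to the choice of $T$. So the algorithm stops at some $k\le\mathrm{OPT}$. ∎

In our applications, the entries of each $a$ are fractions with polynomially bounded numerators and a common polynomially bounded denominator. All numbers therefore have polynomial bit length.

### Proof of Theorem 2

By Lemmas 8 and 9(a), we can compute a $(\theta,\eta)$-linking set of size $O(X\log(2+X))$, where $X=x(G)$. Lemmas 11 and 12 then give the deterministic approximation algorithm.

For the bounds in terms of $\tau^*$, let $x$ be an optimal fractional hitting set, increased slightly to make it positive. Every subdivision of a member of $\mathcal F$ has length at least one. By Lemma 11, every $(\theta,\eta)$-linking set is a solution.

There is such a set of size $O(X\log(2+X))$ in general, and of size $O(X)$ if $G$ is $K_r$-minor-free. Letting $X$ tend to $\tau^*$ proves both bounds. ∎

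### Proof of Theorem 1

Take $q,b,\delta$ from Lemma 8 for the parameters $(\theta,\eta)$. Take $C_1$ from Lemma 10 for this $\delta$ and $\varepsilon=1/(2q)$. Put $C_2=(qC_1+1)b$.

We describe a procedure for Lemma 12 with $f(X)=4C_2X$. Given $(G,x)$, put $X=x(G)$ and start with the solution $S=V(G)$.

While $|S|>4C_2X$, run the procedure of Lemma 8. Answer each request $(G',x')$ using Lemma 10, with the solution $S\cap V(G')$.

If this yields a violated inequality for $(G',x')$, extend it by zero and return it. It is a violated inequality for $(G,x)$, because solutions of $G$ restrict to solutions of $G'$ and $x\le x'$.

Otherwise we obtain a $(\theta,\eta)$-linking set $Y$ with
$$|Y|\le q\bigl(\varepsilon|S|+C_1bX\bigr)+bX=\tfrac12|S|+C_2X<\tfrac34|S|.$$
Apply Lemma 11. If it gives a violated inequality, return it. Otherwise $Y$ is a solution, and we replace $S$ by $Y$.

After $O(\log n)$ iterations we have either a violated inequality or a solution of size at most $4C_2X$. Lemma 12 now gives a solution of size at most $4C_2\cdot\mathrm{OPT}$. Randomness is used only in Lemma 9(b), and the approximation guarantee holds on every run. ∎
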